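# The Weil–Petersson completion and the coarse geometry of the space of Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the completion of the space $\mathcal B_d$ of degree $d$ Blaschke products in McMullen's Weil–Petersson metric, for every $d$. This answers a question of Ivrii. Over each root of unity the completion adds a compact space of dimension $2d-4$, built from parabolic rescaling limits. The degenerations whose rescaling limit falls apart collapse to finitely many points, and to one point when $d\ge4$. We deduce that for $d\geq4$ the space $\mathcal B_d$ is quasi-isometric to the Farey graph modulo translations, and hence is Gromov hyperbolic.

## 1. Introduction

In Sullivan's dictionary, the space $\mathcal B_d$ of marked Blaschke products of degree $d\ge2$ with an attracting fixed point plays the part of Teichmüller space. McMullen [McM08] gave it a Weil–Petersson metric. Two theorems govern the global geometry of the classical metric. Its completion is the augmented Teichmüller space (Masur [Mas76]), and it is quasi-isometric to the pants graph (Brock [Bro03]). We prove counterparts of both.

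He, Lee and Park [HLP25] showed that McMullen's semi-norm defines a distance $d_{WP}$, and that it is non-degenerate transversally to the level sets of the attracting multiplier. Ivrii [Ivr15] proved that the completion of $\mathcal B_2$ contains a point for each root of unity, and conjectured that nothing else is added. For $d\ge3$ he asked what the completion is, what its topology is, and whether the added points are the geometrically finite parameters.

### 1.1. The completion

Let $n=d-1$ and let $\Delta$ be the unit disk. We use McMullen's normal form [McM09] for the marked space denoted $\mathcal B_d^{fm}$ in [HLP25]:
$$f(z)=z\prod_{j=1}^n\frac{z-a_j}{1-\bar a_jz},\qquad \lambda=\prod_j(-a_j).$$
Thus $\mathcal B_d=\operatorname{Sym}^n\Delta$, and $\lambda$ is the multiplier at $0$. Put
$$\mathcal B_d^\circ=\{\mathbf a\in\operatorname{Sym}^n\overline\Delta:|\lambda|<1\},\qquad \delta=\log(1/|\lambda|),\qquad \epsilon=\min(1,\sqrt\delta).$$
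For a root of unity $\omega=e^{2\pi ip/q}$ of order $q$, put
$$\theta=\arg(\lambda/\omega)\in(-\pi,\pi],\qquad y_\omega=\frac{2\pi\delta}{q^2(\delta^2+\theta^2)}.$$
If $\lambda=e^{2\pi i\tau}$, then $y_\omega=\operatorname{Im}\tau/|q\tau-p|^2$. So the sets $\{y_\omega>1\}$ are the disjoint Ford horoballs, and $y_\omega\to\infty$ means that $\delta\to0$ and $\theta/\epsilon\to0$.

The set $E_\omega=\{\boldsymbol\zeta\in\operatorname{Sym}^nS^1:\prod(-\zeta_j)=\omega\}$ is a simplex of dimension $d-2$. Let $R_\omega\subset E_\omega$ be the finite subset where $\zeta_1^q=\dots=\zeta_n^q$. A *chamber* is a component of $E_\omega\setminus R_\omega$. There are no chambers if $d=2$, exactly $q$ if $d=3$, and exactly one if $d\ge4$. When $\lambda\ne0$, we write $\boldsymbol\zeta(f)=(e^{-i\theta/n}a_j/|a_j|)_j\in E_\omega$.

A *shape* over $\boldsymbol\zeta\in R_\omega$ consists of a divisor $\sum_j[(\zeta_j,b_j)]$ on $S^1\times\mathbb R$ with $\sum b_j=0$, together with a probability measure on its support. Shapes form a space $\mathcal P_{\boldsymbol\zeta}$, topologized by convergence of divisors and weak convergence of measures. A shape encodes a cycle of $q$ maps of the form $X-\sum 2r_j/(X-b_j)$; see Section 2.3. Define
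$$\mathcal X_\omega=\{*_C: C\text{ a chamber}\}\ \sqcup\bigsqcup_{\boldsymbol\zeta\in R_\omega}\mathcal P_{\boldsymbol\zeta}.$$

**Theorem 1.** *For every $d\ge2$, the completion of $(\mathcal B_d,d_{WP})$ is $\mathcal B_d^\circ\sqcup\bigsqcup_\omega\mathcal X_\omega$, where $\omega$ runs over the roots of unity. A sequence $f_k\in\mathcal B_d$ converges*

1. *to $\mathbf a\in\mathcal B_d^\circ$ if and only if its zeros converge to $\mathbf a$;*
2. *to a shape in $\mathcal P_{\boldsymbol\zeta}\subset \mathcal X_\omega$ if and only if $y_\omega\to\infty$ and its zeros can be written $a_j=\zeta_j\exp(i\epsilon b_j-\epsilon^2r_j)$ so that the divisor $\sum[(\zeta_j,b_j)]$, with masses $r_j$, converges to that shape;*
3. *to $*_C\in\mathcal X_\omega$ if and only if $y_\omega\to\infty$, $\boldsymbol\zeta(f_k)\in C$ for large $k$, and $\operatorname{dist}(\boldsymbol\zeta(f_k),R_\omega)/\epsilon\to\infty$.*

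Since $\mathcal B_d$ is dense, this determines the topology. For $d=2$ each $\mathcal X_\omega$ is a point, as Ivrii predicted. For $d=3$ it is a chain of $q+1$ closed disks, in which consecutive disks meet at a point $*_C$. For $d\ge4$ it is the wedge of the one-point compactifications of the $\mathcal P_{\boldsymbol\zeta}$, joined at a single point $*_\omega$.

Case (3) has no counterpart for Riemann surfaces. Once the zeros split into two groups, the relative entropy of the groups can be changed at no cost, and the metric forgets the shapes of both.

### 1.2. Coarse geometry

Let $\mathcal F$ be the graph whose vertices are the roots of unity, with an edge whenever two Ford horoballs touch. It is the part of the Farey graph spanned by $[0,1]$, with $0$ and $1$ identified. So it is Gromov hyperbolic and has infinite diameter.

**Theorem 2.** *For $d\ge4$, the map $\omega\mapsto *_\omega$ is a quasi-isometry from $\mathcal F$ to the completion of $\mathcal B_d$. In particular, $(\mathcal B_d,d_{WP})$ is Gromov hyperbolic, and its quasi-isometry type is the same for all $d\ge4$.*

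By contrast, the classical metric is not Gromov hyperbolic in complex dimension at least three [BF06]. We do not determine the quasi-isometry type of $\mathcal B_3$.

To address the last part of Ivrii's question, identify $\mathcal B_d$ with the central hyperbolic component of polynomials, as in [HLP25, Section 3].

**Corollary 3.** *For $d\ge3$, uncountably many polynomials that are not geometrically finite are limits of Weil–Petersson Cauchy sequences.*

### 1.3. Related work

The compactification $\operatorname{Sym}^n\overline\Delta$ is McMullen's [McM09]. The Euclidean boundary of the central component is studied by Luo [Luo21], who uses rescaling limits, and by Cao, Wang and Yin [CWY25].

We borrow several ideas:

- Writing the variation of the potential as $u\circ f-u$, with $u$ holomorphic, comes from [McM08].
- The transfer operator is treated as the adjoint of a composition operator in [BJS13, IU23]. Lemma 2.2(3) is Gordin's martingale argument.
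- Supporting a Beltrami coefficient on a collar in the quotient torus is Ivrii's method for incompleteness [Ivr15].
- The repulsion of real zeros under the backward heat flow goes back to [dB50, CSV94]. The version on the circle is discussed in [Tao18].

### 1.4. Summary of the proofs

Section 3 uses the heat flow to move a degenerating map a short distance to a well-controlled one. Section 4 gives two lower bounds. The metric controls the multiplier outside the deep horoballs, uniformly in $q$, and it controls the shape inside them. Section 5 gives the upper bounds. A quasiconformal deformation makes $\theta=0$, after which real orbits can be estimated directly. This shows that moving the zeros by a smooth vector field is nearly free, which produces the collapse. Section 6 assembles the theorems.

## 2. Preliminaries

We first record elementary estimates, then a formula for the norm, and finally the rescaling limits. Implicit constants depend only on $d$ unless stated otherwise. The formulas of this section hold for all Blaschke products fixing $0$, whether or not they are in normal form.

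### 2.1. Elementary estimates

Put $h(z)=\log(1/|z|)$, $\delta_j=h(a_j)$ and $D(z)=\min_j|z-a_j|$, so that $\delta=\sum\delta_j$. Write $z=e^{ix}$ and $f(z)=e^{iF(x)}$. A prime denotes $d/dx=iz\,d/dz$, and a subscript $z$ denotes the complex derivative. We regard
$$F'=\frac{zf_z}{f}=1+\sum_jP_j,\qquad P_j=\frac{(1-|a_j|^2)z}{(z-a_j)(1-\bar a_jz)}\tag{2.1}$$
as a rational function of $z$. On $S^1$, $P_j$ is the Poisson kernel. In $\Delta$,
$$\sum_j\frac{(1-|a_j|^2)(1-|z|^2)}{2|1-\bar a_jz|^2}\le h(f(z))-h(z)\le\sum_j\frac{(1-|a_j|^2)(1-|z|^2)}{2|z-a_j|^2}.\tag{2.2}$$
Let $m$ be normalized Lebesgue measure on $S^1$. Since $\int\log(1+P_j)\,dm\asymp\sqrt{1-|a_j|}$, the Lyapunov exponent satisfies $\chi=\int\log F'\,dm\asymp\epsilon$.

Every critical point $c\in\Delta$ satisfies
$$D(c)\lesssim\min(1-|c|,\epsilon).\tag{2.3}$$
Indeed, $\operatorname{Re}P_j(z)>0$ when $D(z)\gg1-|z|$, and $|P_j(z)|\le2\delta_j/D(z)^2$.

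**Lemma 2.1.** *Let $R$ be rational of degree at most $N$. Suppose $|R|\le1$ on a set $J$ that is a disk of radius $r$ or an arc of $S^1$ of length $r$. If $z$ is within $Mr$ of $J$ and at least $r/M$ from every pole, then $|R(z)|\le C(N,M)$.*

*Proof.* Write $R=P/Q$. Comparing linear factors gives $|P|\le|Q|\le C|Q(z)|$ on $J$. Now apply Lagrange interpolation to $P$. ∎

### 2.2. The Weil–Petersson norm

Let $\vec v$ be tangent to a smooth family at $f$, and put $w=\dot F/F'$. The velocity $\eta$ of the conjugacy on $S^1$ is Hölder continuous and satisfies
$$\eta\circ F-F'\eta=\dot F,\qquad \eta=-\mathcal Gw,\qquad \mathcal Gw:=\sum_{k\ge0}\frac{w\circ F^k}{(F^k)'}.\tag{2.4}$$
The derivative of $\log F'$ along the conjugacy is
$$\dot\phi=\frac{\dot F'+\eta F''}{F'}=w'+(\eta\circ F)\frac{F''}{F'^2}.\tag{2.5}$$
Up to a universal constant, which we drop, $\|\vec v\|^2=\operatorname{Var}(\dot\phi,m)/\chi$, where $\operatorname{Var}$ is the asymptotic variance [McM08].

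Let $Lg(x)=\sum_{F(x_1)=x}g(x_1)/F'(x_1)$. This is the adjoint in $L^2(m)$ of the isometry $g\mapsto g\circ f$. Differentiating $L1=1$ along the conjugacy gives $L\dot\phi=0$. So the functions $\dot\phi\circ F^k$ are orthogonal, and
$$\|\vec v\|^2=\|\dot\phi\|_2^2/\chi.\tag{2.6}$$
The operator $L$ preserves the space of $H^2$ functions vanishing at $0$. For the Szegő kernel $S_z(\zeta)=1/(1-\bar z\zeta)$ we have $LS_z=S_{f(z)}$.

Write $\eta=\eta_0+2\operatorname{Re}\eta_+$, with $\eta_0$ constant, $\eta_+$ holomorphic in $\Delta$ and $\eta_+(0)=0$. Put
$$u=\eta_+',\qquad\psi=u\circ f-u,\qquad R=\eta_+\circ f-F'\eta_+.$$

**Lemma 2.2.**

1. *$R$ is rational of bounded degree, and its poles in $\mathbb C^*$ are among the $a_j$ and $1/\bar a_j$. On $S^1$, $\dot F=2\operatorname{Re}R-\eta_0(F'-1)$.*
2. *We have $\psi\in H^2$, $\|\psi\|_2\asymp\sqrt\epsilon\,\|\vec v\|$ and $u=-\sum_{k\geq 0}\psi\circ f^k$.*
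3. *For $g\in H^2$, $|\langle\psi,g\rangle|^2\le\|\psi\|_2^2\,(\|g\|_2^2-\|Lg\|_2^2)$.*

*Proof.* The identity in (1) restates (2.4). The function $R$ is meromorphic in $\Delta$ and continuous up to $S^1$. Since $\dot F=-i\dot f/f$ is rational, the identity continues $R$ meromorphically to the sphere.

Differentiation gives $\psi=(R'+\eta_+F'')/F'$. So $\psi$ is continuous on $\overline\Delta$ and $\dot\phi=2\operatorname{Re}\psi$. Together with $u(0)=0$, this gives (2). It also gives $L\psi=0$. Hence $\psi$ is orthogonal to $(Lg)\circ f$, and $\|g-(Lg)\circ f\|_2^2=\|g\|_2^2-\|Lg\|_2^2$ proves (3). ∎

### 2.3. Rescaling limits

If $\lambda\neq0$, write $a_j=e^{is_j-\delta_j}$. Modulo $2\pi$,
$$F=x+\arg\lambda+\sum_jK_j,\qquad K_j=-2\arctan\Big(\tanh\frac{\delta_j}2\,\cot\frac{x-s_j}2\Big),\qquad K_j'=P_j.\tag{2.7}$$

**Lemma 2.3.** *Let $y_\omega(f_k)\to\infty$ and $\sigma_k\in\mathbb R$. Use the coordinate $X=(x-\sigma_k)/\epsilon$ in the source and $(x-\sigma_k-2\pi p/q)/\epsilon$ in the target. Suppose that $((s_j-\sigma_k)/\epsilon,\ \delta_j/\delta)\to(b_j,r_j)$ for $j\in J$, and that the other zeros are at distance $\gg\epsilon$ from $e^{i\sigma_k}$. Then $F$ converges locally uniformly on $\mathbb C\setminus\{b_j\}$ to*
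$$T(X)=X-\sum_{j\in J}\frac{2r_j}{X-b_j}.$$
*Put $B=\prod_J(X-b_j)$ and $Q^c=(T-c)B$. The preimages with bounded $X$ of a point whose coordinate tends to $c\in\mathbb R$ converge to the zeros of $Q^c$. Those of the point $-\omega e^{i\sigma_k}$ converge to the zeros of $B$.*

*Proof.* We have $\theta=o(\epsilon)$. Moreover $K_j\sim-2\delta_j/(x-s_j)$ for $j\in J$, and $K_j=o(\epsilon)$ otherwise. For each $j\in J$, one pole of $f_k$ converges to $b_j$. The statements about preimages follow from the argument principle. ∎

The polynomials $B$ and $Q^0$ determine the divisor and its masses. For $\boldsymbol\zeta\in R_\omega$, we call the $q$ points $\zeta_1\omega^i$ its *sites*. A shape gives a map $T_i$ from each site to the next.

## 3. The heat flow

In this section we construct the smoothing flow and use it to treat the region $|\lambda|<1$.

For $0<t\le1$, call $f$ *$t$-regular* if $\delta_j\ge t$ for all $j$ and $1-|c|\ge\sqrt t$ for all critical points $c\in\Delta$. On $S^1$ put
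$$\rho=\sqrt t+D,\qquad\varkappa=1-1/F'\asymp\min(1,F'-1).$$

**Lemma 3.1.** *If all $\delta_j\ge t$, then*
$$\rho^{-1}\lesssim\sqrt{\varkappa/t},\qquad |F''|\lesssim\varkappa F'^{3/2}/\rho,\qquad\|\rho^{-1}\|_2\lesssim t^{-1/4}.$$
*If $f$ is $t$-regular, then $|z-c|\gtrsim\rho(z)$ on $S^1$ for each critical point $c$. If moreover $|w|\le1/\rho$, then $|w'|\lesssim\rho^{-2}$, and so $\|w'\|_2\lesssim t^{-3/4}$.*

*Proof.* The first estimates follow from $F'-1\gtrsim t/D^2$ and $|F''|\le2(F'-1)/D$. The bound on $|z-c|$ follows from (2.3). The function $w=-i\dot f/(zf_z)$ is rational, and its poles in $\mathbb C^*$ are critical points or their reflections. Lemma 2.1 and Cauchy's estimate therefore bound $w'$. ∎

For a monic polynomial $A=\sum A_lz^l$ of degree $N$, put $H_tA=\sum e^{-tl(N-l)}A_lz^l$. Up to a positive factor, this is the flow $\partial_t\mathcal A=-\mathcal A''$ of $\mathcal A(x)=e^{-iNx/2}A(e^{ix})$. We apply it to $A=z\prod(z-a_j)$ and write $H_tf$ for the result.

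**Proposition 3.2.** *For $t>0$, $H_t$ maps $\operatorname{Sym}^n\overline\Delta$ continuously into $\mathcal B_d$ and multiplies $\lambda$ by $e^{-nt}$. For small $t$, the following hold for $H_tf$:*

- *All $\delta_j\ge t$, and the map is $ct$-regular for some $c=c(d)>0$.*
- *The preimages of any point of $S^1$ are $\gtrsim\sqrt t$ apart.*
- *The velocity of the flow has $w=-\sum_c(\log|z-c|^2)'$, summed over the critical points in $\Delta$, and $|w|\lesssim1/\rho$.*

*Proof.* Let $A$ have its $N$ zeros in $\Delta$. Its Blaschke product equals $\mathcal A/\bar{\mathcal A}$ on $S^1$. The preimages of $e^{2i\beta}$ are the zeros of $Y=\operatorname{Im}(e^{-i\beta}\mathcal A)$, which solves the same heat equation. List these zeros as $x_i$, with $x_{i+N}=x_i+2\pi$. While they are simple, they move by
$$\dot x_i=\frac{Y''}{Y'}(x_i)=\text{p.v.}\sum_{j\ne i}\frac2{x_i-x_j}.$$
Let $g=x_{i+1}-x_i$ be a smallest gap. The $l$-th point on either side of it is at distance at least $\max(lg,2\pi\lfloor l/N\rfloor)$. Hence
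$$\dot g=\frac4g-\sum_{j\ne i,i+1}\frac{2g}{(x_{i+1}-x_j)(x_i-x_j)}\ge\frac4{Ng}-Cg.$$
So the zeros stay real and simple, and $g\gtrsim\sqrt t$ for small $t$. A real zero of $\mathcal A$ would be a multiple zero of some $Y$, so the zeros of $A$ stay in $\Delta$. For $A=z\prod(z-a_j)$, the gap bound passes to the limit when some $a_j\in S^1$. This proves the first assertion.

We have $(l+1)(d-l-1)=l(n-l)+(n-l)$. So the flow acts on $A/z$ as the degree $n$ flow followed by $a_j\mapsto e^{-t}a_j$. Thus $\delta_j\ge t$.

Since $Y=|\mathcal A|\sin(F/2-\beta)$, we get $-w(x_i)=\dot x_i=W'/W$, where $W=|\mathcal A|^2F'=\mathrm{const}\cdot\prod_c|z-c|^2$. The gap bound gives $|W'/W|\lesssim t^{-1/2}$. So $W$ varies by a bounded factor on arcs of length $\sqrt t$. By Lemma 2.1 and Cauchy's estimate, $W$ has no zero within $c\sqrt t$ of $S^1$. Finally, $|w|\lesssim\sum_c|z-c|^{-1}\lesssim1/\rho$ by Lemma 3.1. ∎

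**Proposition 3.3.** *Let $\lambda_0<1$. On $\{|\lambda|\le\lambda_0\}$, with constants depending on $\lambda_0$:*

1. *the coefficients of $A$ move with speed $\lesssim\|\vec v\|$;*
2. *$d_{WP}(f,H_tf)\lesssim t^{1/4}$ for small $t$.*

*In particular, $\|\cdot\|$ is a norm. A sequence in $\{|\lambda|\le\lambda_0\}$ is Cauchy if and only if its zeros converge, and different limits in $\mathcal B_d^\circ$ give different points of the completion.*

*Proof.* (1) We have $|f(z)/z|\le(|z|+\lambda_0)/(1+\lambda_0|z|)$ and $|\psi(z)|\le\|\psi\|_2|z|(1-|z|^2)^{-1/2}$. Summing along orbits gives $|u(z)|\lesssim\|\vec v\|\,|z|(1-|z|)^{-1/2}$. So $|\eta_+|\lesssim\|\vec v\|$.

In normal form, the product of the preimages of $\zeta$ is $(-1)^{d+1}\zeta$. Hence $\sum_{F(x_1)=x}\eta(x_1)=\eta(x)$, which gives $|\eta_0|\lesssim\|\vec v\|$. By (2.4), $|w|\lesssim\|\vec v\|$.

The preimages of $\pm1$ move with speed $|w|$. They are the roots of the monic polynomials $A\mp\prod(1-\bar a_jz)$, whose average is $A$.

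(2) Here $F'\ge1+c$, so along the flow $|\eta|\lesssim\sup|w|\lesssim t^{-1/2}$. By (2.5) and Lemma 3.1, $\|\vec v\|\lesssim t^{-3/4}$.

The last assertions follow from (1), (2) and the continuity of $H_t$ on $\operatorname{Sym}^n\overline\Delta$. ∎

**Lemma 3.4.** *In the setting of Lemma 2.3, fix $\kappa>0$. Then $H_{\kappa\delta}f_k$ has exactly $|J|$ zeros at distance $O(\epsilon)$ from $e^{i\sigma_k}$. In the same coordinates, its rescaling limit has polynomials $e^{-\kappa\partial^2}B$ and $e^{-\kappa\partial^2}Q^0$. The new $b_j$ are distinct, and the new $r_j$ are at least $\kappa$.*

*Proof.* Take the function $Y$ attached to $\mp\omega e^{i\sigma_k}$. It is a product of $d$ sines. After normalization, $Y(\sigma_k+\epsilon X)$ converges on $\mathbb C$ to $B$ or to $Q^0$, and is bounded by $C(1+|X|)^de^{d\epsilon|X|}$. The operator $e^{-\kappa\partial^2}$ is a Gaussian average over imaginary translations, so it passes to the limit. Now apply Lemma 2.3 to subsequences of $H_{\kappa\delta}f_k$. The last sentence follows from Proposition 3.2. ∎

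## 4. Lower bounds

We show that the metric controls the multiplier (Section 4.1) and the shape (Section 4.2).

### 4.1. The multiplier

Put $y=\max_\omega y_\omega$.

**Proposition 4.1.** *For each $y_1$ there is $C$ such that $|\dot\lambda/\lambda|\le C\delta\,\|\vec v\|$ whenever $y\le y_1$ and $\delta\le1$.*

*Proof.* Constants may depend on $y_1$. By Proposition 3.3 we may assume that $\epsilon$ is small. The lattice $2\pi(\mathbb Z+\tau\mathbb Z)$ has covolume $2\pi\epsilon^2$, and its nonzero vectors have length $\gtrsim\epsilon$. So it is $C_0\epsilon$-dense for some $C_0$. Put $N=8C_0$.

*(Step 1) An averaging principle.* Let $U$ be bounded, holomorphic and $2\pi$-periodic on $\{\operatorname{Im}\xi>b\}$, continuous up to the boundary, with $U(i\infty)=0$. We claim that
$$\sup|U|\le2\sup\{|U(\xi+2\pi j\tau)-U(\xi)|:\operatorname{Im}\xi=b,\ 0\le j\le N/\epsilon\}.\tag{4.1}$$
Choose $\xi$ on the boundary line where $|U|$ is largest. Each point of height $b+N\epsilon/2$ is within $C_0\epsilon$ of some $\xi+2\pi j\tau$ with $0\le j\le N/\epsilon$, modulo $2\pi$. By Cauchy's estimate, the values of $U$ at these two points differ by at most $\frac13\sup|U|$. The mean of $U$ at that height is zero, and (4.1) follows.

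*(Step 2) We linearize $f$ down to depth $O(\epsilon)$.* For $\operatorname{Im}\xi$ large, the inverse Koenigs map gives $\Phi(\xi)=\xi+o(1)$. It commutes with translation by $2\pi$ and satisfies $\Phi(\xi+2\pi\tau)=F(\Phi(\xi))$. Let $M$ be large. Let $b$ be the least number such that $\Phi$ extends to $\{\operatorname{Im}\xi>b\}$ with
$$|\log\Phi'|\le1/10,\qquad\operatorname{Im}\Phi\ge M\epsilon.$$
Then $\Phi$ is bi-Lipschitz there. Since $F'\ne0$ on $\{\operatorname{Im}x\ge M\epsilon\}$, the functional equation continues $\Phi$ across the boundary line.

For $\xi$ on that line and $0\le j\le N/\epsilon$, put $z_j=\exp(i\Phi(\xi+2\pi j\tau))=f^j(z_0)$. The points $\xi+2\pi j\tau$ are $c\epsilon$-separated modulo $2\pi$ and lie in a band of height $N\epsilon$. Hence a disk of radius $r\ge\epsilon$ centered near $S^1$ contains $\lesssim r/\epsilon$ of the $z_j$. Since $D(z_j)\gtrsim M\epsilon$,
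$$\sum_j\delta/D(z_j)^2\lesssim1/M,\tag{4.2}$$
with a constant independent of $M$.

By (2.1), (4.2) and (4.1) applied to $U=\log\Phi'$, we have $|\log\Phi'|\le1/20$ once $M$ is large. By minimality of $b$, $\operatorname{Im}\Phi(\xi)=M\epsilon$ at some point $\xi$ of the line. For this $\xi$, (2.2) and (4.2) give $h(z_j)\le2M\epsilon$. The points $\xi+2\pi j\tau$ come within $O(\epsilon)$ of every point of the line, modulo $2\pi$. So $\operatorname{Im}\Phi\le3M\epsilon$ on the whole line, if $M$ is large.

Fix such an $M$. The image of $\Phi$ contains $\{\operatorname{Im}x>3M\epsilon\}$, and $h(z_j)\asymp\epsilon$ for every $\xi$ on the line.

*(Step 3) We bound $u$.* For $l\le N/\epsilon$ we have $u(z_l)-u(z_0)=\langle\psi,g\rangle$, where $g=\sum_{j<l}S_{z_j}$ and $Lg=\sum_{1\le j\le l}S_{z_j}$. Note that
$$2\operatorname{Re}\langle S_{z_i},S_{z_j}\rangle=1+\frac{1-|z_iz_j|^2}{|1-\bar z_iz_j|^2}.$$
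The constant terms cancel in $\|g\|_2^2-\|Lg\|_2^2$. The counting bound of Step 2 then gives
$$\|g\|_2^2-\|Lg\|_2^2\le\sum_{j<l}\frac{1-|z_0z_j|^2}{|1-\bar z_0z_j|^2}\lesssim\frac1\epsilon.$$
By Lemma 2.2, $|u(z_l)-u(z_0)|\lesssim\|\vec v\|$. Applying (4.1) to $u\circ e^{i\Phi}$ shows that $|u|\lesssim\|\vec v\|$ on $\{h>3M\epsilon\}$.

*(Step 4) We recover $\dot\lambda$.* Evaluating the identity of Lemma 2.2(1) at $z=0$ gives $|\dot\lambda/\lambda|=|R(\infty)|$. Also $R(0)=0$. So we must bound the sum of the residues of $R\,dz/z$ in $\mathbb C^*$.

Cover the pairs $\{a_j,1/\bar a_j\}$ by disjoint disks $\Omega$ of radius $\asymp\epsilon$ whose boundaries stay at distance $\geq\epsilon$ from these points. For each $\Omega$, choose a disk $B(z_*,\epsilon)\subset\{h>3M\epsilon\}$ at distance $O(\epsilon)$ from it. Put
$$\tilde R=R+\eta_+(z_*)(F'-1)-\mathrm{const}=\eta_+\circ f-\eta_+-(F'-1)(\eta_+-\eta_+(z_*))-\mathrm{const},$$
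with the constant chosen so that $\tilde R(z_*)=0$. Since $f$ has equally many zeros and poles in $\Omega$, the forms $R\,dz/z$ and $\tilde R\,dz/z$ have the same integral over $\partial\Omega$.

On $B(z_*,\epsilon)$, Step 3 gives $|\tilde R'|\lesssim\|\vec v\|$, so $|\tilde R|\lesssim\epsilon\|\vec v\|$. By Lemma 2.1 the same bound holds on $\partial\Omega$. So each integral is $O(\epsilon^2\|\vec v\|)$. ∎

The hyperbolic metric $|d\lambda|/(|\lambda|\delta)$ of the punctured disk is complete, and $\log y$ is $1$-Lipschitz for it. So for each $y_1\geq 10$, the paths crossing a shell $\{y_1\le y_\omega\le2y_1\}$ have lengths bounded below. We obtain the following.

**Corollary 4.2.** *A Cauchy sequence with $|\lambda|\to1$ satisfies $y_\omega\to\infty$ for a unique $\omega$. If $y_\omega(f_k)\to\infty$ and $\gamma_k$ are paths from $f_k$ with lengths tending to $0$, then $\min_{\gamma_k}y_\omega\to\infty$.*

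### 4.2. The shape

**Lemma 4.3.** *Let $M\ge1$ and let $\delta$ be small in terms of $M$. Let $c$ be a critical point with $1-|c|\ge\epsilon/M$. For $z\in\Delta$ with $|z-c|\le M\epsilon$,*
$$|u(z)-u(c)|\le C(M)\,\|\vec v\|\sqrt{\epsilon/h(z)}.$$

*Proof.* Constants may depend on $M$. Since $F'(c)=0$, some $|P_j(c)|\ge1/n$. So some zero $a=a_j$ has $\delta_j\asymp\delta$ and $|a-c|\lesssim\epsilon$.

Let $|z-c|\lesssim\epsilon$. The function $g(\zeta)=2\zeta^2/(1-\bar z\zeta)^3$ represents the second derivative at $z$. So $u_{zz}(z)=-\langle\psi,\sum_kL^kg\rangle$, and Lemma 2.2(3) gives
$$|u_{zz}(z)|^2\le2\|\psi\|_2^2\sum_{k\ge0}|\langle g\circ f^k,g\rangle|=2\|\psi\|_2^2\sum_{k\ge0}|(g\circ f^k)_{zz}(z)|.\tag{4.3}$$

Put $z_k=f^k(z)$, $h_k=h(z_k)$ and $D_k=|1-\bar zz_k|$. The map $f^k$ sends the hyperbolic unit ball about $z$ into the one about $z_k$. So, while $|z_k|\ge1/2$, Cauchy's estimate bounds the $k$-th term by $Ch_0^{-2}h_kD_k^{-4}$.

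By (2.2), $h_{k+1}\ge(1+c_1\gamma_k)h_k$ with $c_1>0$ and $\gamma_k=\delta/(D_k^2+\delta)$. Since $D_k\gtrsim h_k$,
$$\sum_k\frac{h_k}{D_k^4}\lesssim\sum_k\gamma_k\Big(\frac1{\delta h_k}+\frac1{h_k^3}\Big)\lesssim\frac1{\delta h_0}+\frac1{h_0^3}.$$
Once $|z_k|<1/2$, the images of the ball shrink towards $0$ by a factor $1-c_2\delta$ at each step. Those terms contribute $O(h_0^{-2}/\delta)$.

Since $h_0\lesssim\epsilon$, we conclude from (4.3) that $|u_{zz}(z)|\lesssim\|\psi\|_2\,h(z)^{-5/2}$. At the critical point, $|u_z(c)|=|\psi_z(c)|\lesssim\|\psi\|_2\,\epsilon^{-3/2}$. Integrate twice, starting from $c$. ∎

**Proposition 4.4.** *Suppose $f_k$ and $g_k$ satisfy condition (2) or (3) of Theorem 1, and $d_{WP}(f_k,g_k)\to0$. Then they satisfy it for the same point of the same $\mathcal X_\omega$.*

*Proof.* Join $f_k$ to $g_k$ by paths $\gamma_k$ with lengths tending to $0$. By Corollary 4.2, $\omega$ is the same, and $y_\omega\to\infty$ uniformly on $\gamma_k$. Constants may depend on $q$.

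Suppose first that $f_k$ satisfies (2), and let $e^{i\sigma_i}$, $i\in\mathbb Z/q$, be the sites in dynamical order. For $f_k$, mark the *reference points* $\sigma_i$ and $\sigma_i+\epsilon$. Also mark their preimages at distance $O(\epsilon)$ from $\sigma_{i-1}$. Transport the marked points along $\gamma_k$ by the conjugacy.

The *data* of a map are its divisor, its masses and its marked points, in the coordinates $(x-\sigma_i)/\epsilon$. By Lemma 2.3, the initial data converge. Choose a compact neighborhood of their limit in which the reference points stay distinct. Stop $\gamma_k$ when it first reaches the boundary of this neighborhood, or at its end.

Every shape has total mass $1$. So its return map at each site has degree at least two, and hence has a critical point in the upper half-plane. By compactness, $f^q$ has a critical point $c_i$ near each site with $h(c_i)\asymp\epsilon$, uniformly along the stopped paths.

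Apply Lemma 4.3 to $f^q$, which has the same $u$ and the same $\|\vec v\|$. Since $u(f(c_i))-u(c_i)=\psi(c_i)=O(\|\vec v\|)$, the numbers $u(c_i)$ agree up to $O(\|\vec v\|)$. Integrating once more, we find $\beta\in\mathbb R$ such that
$$\eta(x)-\eta(\tilde x)=\beta(x-\tilde x)+O(\epsilon\|\vec v\|)$$
for all marked points $x,\tilde x$ at a common site. So $x-\tilde x$, divided by the distance between the reference points at $\sigma_0$, has derivative $O(\|\vec v\|)$.

Pass to a subsequence along which the final data converge. The final marked points are then the images of the initial ones under maps $X\mapsto\alpha X+e_i$, with a common $\alpha>0$.

The marked preimages at a site are the zeros of two polynomials $Q^c$, and these determine $B$ and $T_i$. So the final maps satisfy
$$\tilde T_i(\alpha X+e_i)=\alpha T_i(X)+e_{i+1},$$
and the divisors correspond. Expansion at infinity gives $e_i=e_{i+1}$. The total mass gives $\alpha=1$, and $\sum b_j=0$ gives $e_i=0$. Thus the final and initial data have the same limit. So $\gamma_k$ was not stopped early, and $g_k$ satisfies (2) for the same shape.

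It remains to consider sequences that satisfy (3) for different chambers. Then $\gamma_k$ contains a map $\tilde f_k$ with $\boldsymbol\zeta(\tilde f_k)\in R_\omega$. A subsequence of $\tilde f_k$ satisfies (2), which contradicts the first case. ∎

## 5. Upper bounds near a root of unity

We first arrange that $\theta=0$ (Section 5.1). We then estimate the metric on that locus (Section 5.2) and prove the collapse (Section 5.3).

### 5.1. Pinching

**Proposition 5.1.** *Let $y_\omega(f)\ge1/2$. There is a path from $f$ of length $\lesssim y_\omega(f)^{-1/5}$ along which $y_\omega\ge y_\omega(f)$, $y_\omega\to\infty$, and eventually $\theta=0$. The constant does not depend on $\omega$.*

*Proof.* Throughout, $\delta\le4\pi$.

*(Step 1) A formula for $\dot\phi$.* Let $\mu$ be an invariant Beltrami coefficient, symmetric in $S^1$, with $|\mu|\lesssim1$. Let $V$ be the associated vector field, with $\bar\partial V=\mu$, normalized to fix $0$ and $\infty$ [AB60].

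Write $F'=\prod_b(1-z/b)^{m_b}$. The zeros and poles $b$ move with $V$. Since $F'(\infty)=1$ throughout the deformation, $\sum m_b=0$ and $\sum m_bV(b)/b=0$. Hence
$$\dot\phi(z)=\sum_bm_b\frac{V(z)-V(b)}{z-b}.$$
The right side is defined on $\mathbb C$, has at worst logarithmic singularities, and vanishes at $\infty$. Its $\bar\partial$-derivative is $\mu\Psi$, where $\Psi=(\log F')_z$. So it is the Cauchy transform of $\mu\Psi$. Minkowski's inequality and the symmetry give
$$\|\dot\phi\|_2\lesssim\int_\Delta\frac{|\mu||\Psi|}{|z|\sqrt{1-|z|}}\,dA.\tag{5.1}$$

We have $|\Psi|\le\sum|m_b|/|z-b|$ everywhere, and $\Psi=O(\delta)$ near $0$. Wherever $\sum\delta_j/|z-a_j|^2\le1/4$, we also have
$$|\Psi|\lesssim\sum_j\delta_j/|z-a_j|^3.\tag{5.2}$$
Use the first bound where $D\lesssim\epsilon$ and (5.2) elsewhere. The whole integral in (5.1) is then $O(\sqrt\epsilon)$, so $\|\vec v\|\lesssim1$. For $h_0\le\epsilon$, the region $\{h\le h_0\}$ contributes $O(\sqrt{h_0}\log(2\epsilon/h_0))$.

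*(Step 2) The deformation.* Write the torus $\mathbb C^*/\lambda^{\mathbb Z}$ as $\mathbb C/(\mathbb Z+\tau'\mathbb Z)$, with the loop $q\tau-p$ horizontal. Then $y:=\operatorname{Im}\tau'=y_\omega$, and $\{\theta=0\}$ is a vertical line in the $\tau'$-plane.

The Koenigs map sends the critical points to at most $n$ points of the torus. So some horizontal annulus of height $y/n$ avoids them. Deform its middle third by $\xi\mapsto\xi+s\operatorname{Im}\xi$, with $s\in\mathbb C$ and $|s|\le1/2$, and pull the deformation back to $\Delta$. This changes $\tau'$ by $sy/(3n)$.

Along the deformation, the tangent vector comes from a bounded $\mu$. It is supported over a band at distance $\asymp y$ from both edges of an annulus of height $\asymp y$ that avoids the critical points. We claim that
$$\|\vec v\|\lesssim y^{-1/5}.\tag{5.3}$$

Granting this, we repeat such steps, choosing a new annulus each time. Move $\tau'$ upward until $y$ exceeds its distance to the line $\{\theta=0\}$. Then move it horizontally to that line, and then upward to infinity. The lengths form a geometric series.

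*(Step 3) Proof of (5.3).* By Step 1 we may assume that $y$ is large. Each component of the preimage of the annulus in $\Delta$ is conformally a strip of height $\asymp y$, and omits $0$. There are $q$ *principal* components, coming from the local inverse of the Koenigs map at $0$. They are permuted cyclically, and $f^q$ acts on each as the unit translation. Every other component eventually maps onto a principal one.

Let $z\in\operatorname{supp}\mu$ lie in a principal component. Harnack's inequality for $h$ on the strip gives
$$h(f(z))\le h(f^q(z))\le(1+C/y)h(z).\tag{5.4}$$
If $|z|\ge1/2$, then (2.2) yields $|z-a_j|\gtrsim\sqrt{y\delta_j}$ for all $j$. By (5.2), these points contribute $\lesssim\sum\delta_j(y\delta_j)^{-3/4}\lesssim\sqrt\epsilon\,y^{-3/4}$ to (5.1). The disk $|z|\le1/2$ contributes $O(\delta)$, which is no larger because $\delta\lesssim1/y$.

For any other $z\in\operatorname{supp}\mu$, let $z_1$ be its last iterate outside the principal components. The point $f(z_1)$ has another preimage that satisfies (5.4). The sum of $h$ over all preimages of a point equals the value of $h$ at that point. Hence $h(z_1)\lesssim h(f(z_1))/y$.

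By (2.2), either $h(z_1)\le2\delta$, or $h(f(z_1))-h(z_1)\lesssim\delta/\min(1,h(z_1))$. In both cases $h(z)\le h(z_1)\lesssim\epsilon/\sqrt y$. By Step 1, these points contribute $O(\sqrt\epsilon\,y^{-1/4}\log y)$. Now (2.6) gives (5.3). ∎

### 5.2. Estimates when $\theta=0$

In the rest of Section 5, constants may depend on $q$. In this subsection $\theta=0$, and $\delta$ is small in terms of $q$.

**Lemma 5.2.** *Suppose all $\delta_j\ge t$.*

1. *If $|w|\le1/\rho$, then $|\mathcal Gw\circ F|\lesssim t^{-1/2}\log(2\delta/t)\,(F'/\varkappa)^{1/2}$.*
2. *If $t\asymp\delta$ and $|w|\le\varkappa^{3/8}$, then $|\mathcal Gw\circ F|\lesssim(F'/\varkappa)^{5/8}$.*

*Here $w$ may be any function on the circle.*

*Proof.* Let $G=F^q$ and write $f^q(z)/z=e^{iK(x)}$ with $K\in(-\pi,\pi]$. Put $K'=G'-1$. Then $K'\gtrsim\delta$, and $K'(x)\ge\varkappa(F^ix)$ for $0\le i<q$.

For a finite Blaschke product $b$, the kernel $(1-b(z)\overline{b(\zeta)})/(1-z\bar\zeta)$ is positive semidefinite on $\overline\Delta$. Apply the Cauchy–Schwarz inequality to $b=f^q/z$ at the points $z$ and $0$, using $\lambda^q>0$. Then apply it to $b=f^i/z$ at the points $z$ and $f^q(z)$. For $1\le i\le q$, this gives
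$$K^2\lesssim\delta K',\qquad|e^{iK(F^ix)}-e^{iK(x)}|\le\sqrt{K'(x)K'(Gx)}\;|e^{iK(x)}-1|.\tag{5.5}$$

Since $|P_j'|\lesssim P_j^{3/2}/\sqrt t$, the chain rule shows that $\mathsf b=\min(1,K')^{-1/2}$ is $C/\sqrt t$-Lipschitz. Put $x_k=G^k(x)$ and
$$\mathfrak a=\min\big(1,\max(K',K^2/t)\big).$$

*(Step 1) We show that*
$$\mathfrak a(x_k)\gtrsim\mathfrak a(x)/(G^k)'(x).\tag{5.6}$$
Call the step from $x_l$ to $x_{l+1}$ *singular* if $K'\ge1$ somewhere on the arc from $x_l$ to $x_l+K(x_l)$.

After a singular step, $\mathfrak a(x_{l+1})\gtrsim1/G'(x_l)$. Indeed, if $|e^{iK}-1|$ drops by more than half, then (5.5) gives $K'(x_l)K'(x_{l+1})\ge1/4$. Otherwise $\mathsf b(x_{l+1})\le1+C|K(x_{l+1})|/\sqrt t$, which forces $\mathfrak a(x_{l+1})\gtrsim1$.

Now consider a run of non-singular steps from $x_l$ to $x_k$. Along it $K$ is small, continuous and increasing. So the orbit moves in one direction and $|K|$ does not decrease. If $\mathsf b(x_k)\le2\mathsf b(x_l)$, then $K'(x_k)\gtrsim K'(x_l)$. Otherwise the orbit has crossed an arc of length $\gtrsim\sqrt t\,\mathsf b(x_l)$ on which $\mathsf b\le2\mathsf b(x_l)$. Integrating $K'$ over this arc gives $K(x_k)^2/t\gtrsim K'(x_l)$. In either case $\mathfrak a(x_k)\gtrsim\mathfrak a(x_l)$.

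Starting from the last singular step before $k$, or from $0$ if there is none, we obtain (5.6).

*(Step 2) We sum over a block.* The $l$-th *block* is the set of $k$ with $e^{l/10}\le(G^k)'(x)<e^{(l+1)/10}$. Let $\mathfrak a_*$ be the minimum of $\mathfrak a(x_k)$ on a block, and let $\Sigma$ be the sum of $|w(F^ix_k)|$ over $k$ in the block and $0\le i<q$. We claim that
$$\Sigma\lesssim(t\mathfrak a_*)^{-1/2}\log(2\delta/t)\ \text{ in case (1)},\qquad\Sigma\lesssim\mathfrak a_*^{-5/8}\ \text{ in case (2)}.$$
The last index of the block contributes $O(\sup|w|)$, which is acceptable. Discard it. The remaining indices satisfy $\sum K'(x_k)\le1/9$.

In case (2), $\mathfrak a\asymp\min(1,K')$ by (5.5). So $\Sigma\lesssim\sum K'(x_k)^{3/8}\lesssim\mathfrak a_*^{-5/8}$.

In case (1), Lemma 3.1 gives $\rho(F^ix_k)^{-2}\lesssim K'(x_k)/t$. If $K'(x_k)\ge\mathfrak a_*$ for all $k$, then $\Sigma\lesssim\sum K'(x_k)/\sqrt{t\mathfrak a_*}$, and we are done.

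Otherwise, some index has $\mathsf K:=|K(x_k)|\ge\sqrt{t\mathfrak a_*}$. By (5.5), for each $i$ the points $F^ix_k$ form a monotone progression with steps $\asymp\mathsf K$. Its number of terms is $\lesssim\min(\delta/\mathsf K^2,1/\delta)$, so its total length is bounded. Hence at most $C(1+r/\mathsf K)$ terms have $\rho\le r$.

Put $\rho_*=\sqrt{t/\mathfrak a_*}$, and split the terms into three groups.

- Those with $\rho\le\rho_*$ satisfy $1/\rho\lesssim\rho_*K'(x_k)/t$, and contribute $O(\rho_*/t)$.
- Those with $\rho_*<\rho\le\rho_*\delta/t$ contribute $O(1/\rho_*+\mathsf K^{-1}\log(2\delta/t))$, by dyadic decomposition.
- The rest contribute $O\big((\delta/\mathsf K^2)\cdot t/(\rho_*\delta)\big)$.

Each contribution satisfies the claimed bound.

*(Step 3) Conclusion.* On the $l$-th block, $\mathfrak a_*\gtrsim e^{-l/10}\mathfrak a(x)$ by (5.6). The terms of $\mathcal Gw$ in that block carry a factor at most $e^{-l/10}$. Summing over $l$ gives, in the two cases,
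$$|\mathcal Gw|\lesssim(t\mathfrak a)^{-1/2}\log(2\delta/t),\qquad|\mathcal Gw|\lesssim\mathfrak a^{-5/8}.\tag{5.7}$$
Finally,
$$|\mathcal Gw(Fx)|\le q\sup|w|+|\mathcal Gw(Gx)|\,F'(x)/G'(x),$$
and $\mathfrak a(Gx)\gtrsim\varkappa(x)/G'(x)$ by (5.6). The lemma follows. ∎

When we move zeros below, we keep $\arg\lambda$ fixed in (2.7). We then restore the normal form by conjugating with a continuously varying rotation, which does not affect the norm.

**Proposition 5.3.**

1. *For $0<\kappa\le1$, the path $\kappa\mapsto H_{\kappa\delta}f$ has speed $\lesssim\kappa^{-3/4}\log(2/\kappa)$.*
2. *Let $f$ be $t$-regular. Suppose that only zeros with $\delta_j\asymp t$ move, and that $|\dot s_j|\le\sqrt t$ and $|\dot\delta_j|\le t$. Then $\|\vec v\|\lesssim(t/\delta)^{1/4}\log(2\delta/t)$.*

*Proof.* Let $f$ be $t$-regular and $|w|\le1/\rho$. Lemmas 3.1 and 5.2(1) bound the two terms of (2.5):
$$|\dot\phi|\lesssim\rho^{-2}+t^{-1/2}\rho^{-1}\log(2\delta/t).\tag{5.8}$$
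So $\|\vec v\|\lesssim t^{-3/4}\delta^{-1/4}\log(2\delta/t)$. Part (1) now follows from Proposition 3.2.

In (2), a moving zero contributes $O(\sqrt t\,P_j+t/|z-a_j|)$ to $\dot F$, and $F'\gtrsim1+t/|z-a_j|^2$. Hence $|w|\lesssim t/\rho$. ∎

**Proposition 5.4.** *Suppose all $\delta_j\ge\delta/M$, and let $\epsilon\le\ell\le1$. Let $V$ be a $2\pi/q$-periodic real function with $|V'|\le M$ and $|V''|\le M/\ell$. The variation*
$$\dot s_j=V(s_j),\qquad\dot\delta_j=2V'(s_j)\delta_j$$
*satisfies $\|\vec v\|\le C(q,M)(\epsilon/\ell)^{1/4}$.*

*Proof.* Put $D_j=|z-a_j|$ and $\gamma=(\epsilon/\ell)^{1/4}$. On $S^1$ we have $F'\asymp1+\delta/D^2$, $|F''|\lesssim\delta/D^3$ and $|K_j|\lesssim\delta/D_j$. Let $\mathcal D$ be the parameter derivative plus $V\partial_x$.

Fix $j$. Put $\varphi=(x-s_j)/2\in[-\pi/2,\pi/2]$, $e_j=\tanh(\delta_j/2)$ and $\beta=V'(s_j)$. Then
$$\mathcal D\varphi=\beta\varphi+O(\min(|\varphi|,\varphi^2/\ell)),\qquad\mathcal De_j=2\beta e_j(1+O(\delta^2)).$$
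Substitute these into $K_j=-2\arctan(e_j\cot\varphi)$ and $P_j=e_j/(\sin^2\varphi+e_j^2\cos^2\varphi)$. Since $\cot\varphi-\varphi\csc^2\varphi$ is bounded, we obtain
$$\mathcal DK_j=\beta K_j+O(\delta/\ell+K_j^2),\qquad|\mathcal DK_j|\lesssim\frac\delta{D_j},\qquad\frac{|\mathcal DP_j|}{P_j}\lesssim\frac{\delta^2}{D_j^2}+\frac{D_j}\ell.$$

By periodicity of $V$,
$$E:=\dot F+VF'-V\circ F=\sum_j\mathcal DK_j-\Big(V\big(x+\textstyle\sum K_j\big)-V(x)\Big).$$
The linear terms cancel up to $(V'(s_j)-V'(x))K_j=O(\delta/\ell)$. So $|E|\lesssim\min(\delta F'/\ell,\ \delta/D)$. Thus $\tilde w=E/F'$ satisfies
$$|\tilde w|\lesssim\min(\delta/\ell,\ \delta/D,\ D),\qquad\text{and hence}\qquad|\tilde w|\lesssim\epsilon\gamma\varkappa^{3/8}.$$

By (2.4), $\eta=V-\mathcal G\tilde w$. So (2.5) becomes
$$\dot\phi=\frac{\sum\mathcal DP_j}{F'}-\tilde w\,\frac{F''}{F'}-(\mathcal G\tilde w\circ F)\frac{F''}{F'^2}.$$
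The first term has squared $L^2$ norm $O(\delta+\epsilon^3/\ell^2)$. The second is $O(\min(1,\delta/(\ell D)))$ pointwise, so its squared norm is $O(\delta/\ell)$.

By Lemma 5.2(2), the third term is $O(\gamma(D/\epsilon)^{-1/4})$ for $D\le\epsilon$ and $O(\gamma(D/\epsilon)^{-7/4})$ for $D\ge\epsilon$. Its squared norm is $O(\epsilon\gamma^2)$. Altogether $\|\dot\phi\|_2^2\lesssim\epsilon\gamma^2$. ∎

### 5.3. The collapse

A *configuration* is a tuple $\mathsf c=(\zeta_j,b_j,r_j)_{j=1}^n$ with $\boldsymbol\zeta\in E_\omega$, $b_j\in\mathbb R$ and $r_j>0$, in which the pairs $(\zeta_j,b_j)$ are distinct. A *cluster* is a class of indices with the same value of $\zeta_j^q$. Let $\ell(\boldsymbol\zeta)$ be the smallest distance between distinct points $\zeta_j\omega^i$, capped at $1$.

For small $\alpha>0$, let $f_{\mathsf c,\alpha}$ be the map with $\theta=0$ and zeros $\zeta_j\exp(i\alpha b_j-\alpha^2r_j)$. We conjugate it to normal form by a rotation of size $O(\alpha)$.

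Apply Proposition 5.4 with $V=x-\arg(\zeta_j\omega^i)$ near each point $\zeta_j\omega^i$. It shows that $\Xi(\mathsf c)=\lim_{\alpha\to0}f_{\mathsf c,\alpha}$ exists in the completion, and that
$$d_{WP}(f_{\mathsf c,\alpha},\Xi(\mathsf c))\le C\,(\alpha/\ell(\boldsymbol\zeta))^{1/4}\quad\text{for }\alpha\le\ell(\boldsymbol\zeta)/C.\tag{5.9}$$
Here $C$ depends only on $q$ and on bounds for $|b_j|$ and $r_j^{\pm1}$.

At a point carrying $|J|$ zeros, the limit $T$ of Lemma 2.3 has $|J|$ critical points in the upper half-plane. These account for all the critical points of $f_{\mathsf c,\alpha}$ in $\Delta$. So $f_{\mathsf c,\alpha}$ is $c\alpha^2$-regular for small $\alpha$, locally uniformly in $(\mathbf b,\mathbf r)$. By Proposition 5.3(2), $\Xi$ is continuous in $(\mathbf b,\mathbf r)$.

**Lemma 5.5.** *If $\boldsymbol\zeta\notin R_\omega$, then $\Xi(\mathsf c)$ depends only on the chamber of $\boldsymbol\zeta$.*

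*Proof.* *(Step 1) Two free moves.* The point $\Xi(\mathsf c)$ does not change if we replace $(b_j,r_j)$ by $(\kappa b_j,\kappa^2r_j)$ in one cluster. Nor does it change if $\boldsymbol\zeta$ moves along a smooth path in $E_\omega$ that preserves the clusters. Indeed, both moves are generated by functions $V$ that are affine near each cluster. By Proposition 5.4, their lengths at scale $\alpha$ are $O(\alpha^{1/4})$.

*(Step 2) $\Xi(\mathsf c)$ depends only on $\boldsymbol\zeta$.* Take two choices of $(b_j,r_j)$ for one cluster. After relabeling indices with equal $\zeta_j$, the segment between them consists of configurations. Rescale this whole segment by a small $\kappa$, as in Step 1.

The resulting maps are $c\kappa^2\alpha^2$-regular for small $\alpha$, with $c$ independent of $\kappa$. Since there is another cluster, $\delta\asymp\alpha^2$. By Proposition 5.3(2), the two limits are at distance $O(\kappa^{1/2}\log(1/\kappa))$. They do not depend on $\kappa$, so they coincide. We write $\Xi(\boldsymbol\zeta)$ for the common limit.

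*(Step 3) $\Xi(\boldsymbol\zeta)$ is locally constant.* Let $\boldsymbol\zeta'=(\zeta_je^{ib'_j})\in E_\omega$ be close to $\boldsymbol\zeta$, and put $\boldsymbol\zeta^s=(\zeta_je^{isb'_j})$. For $0<s\le1$ the clusters of $\boldsymbol\zeta^s$ do not change. So $\Xi(\boldsymbol\zeta^s)=\Xi(\boldsymbol\zeta')$, and $\ell(\boldsymbol\zeta^s)\ge cs$ for some $c>0$.

For large $\Lambda$, the configurations $(\zeta_j,\Lambda b'_j+j,1)$ and $(\zeta_j^{\Lambda\alpha},j,1)$ give the same map at scale $\alpha$. Apply (5.9) to the second, and let $\alpha\to0$. We get $d_{WP}(\Xi(\boldsymbol\zeta),\Xi(\boldsymbol\zeta'))\le C(c\Lambda)^{-1/4}$. Now let $\Lambda\to\infty$. ∎

**Proposition 5.6.** *A sequence satisfying condition (2) or (3) of Theorem 1 is Cauchy. Its limit depends only on the corresponding point of $\mathcal X_\omega$.*

*Proof.* By Proposition 5.1, we can move $f_k$ by $o(1)$ so that $\theta=0$, keeping $y_\omega\to\infty$. Every subsequence of the new sequence has a further subsequence satisfying (2) or (3). By Proposition 4.4, the new sequence satisfies the same condition as the old one.

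Fix a small $\kappa>0$. By Proposition 5.3(1),
$$d_{WP}(f_k,H_{\kappa\delta}f_k)\lesssim\kappa^{1/4}\log(2/\kappa).\tag{5.10}$$
Pass to a subsequence along which the rescaled zeros converge in groups, as in Lemma 2.3. By Lemma 3.4, $H_{\kappa\delta}f_k=f_{\mathsf c_k,\epsilon_k}$ for configurations $\mathsf c_k$ with the following properties. Their $(\mathbf b,\mathbf r)$ converge, with $r_j\ge\kappa$ and with distinct limits $b_j$ at each point. Also $\ell(\boldsymbol\zeta_k)/\epsilon_k\to\infty$. By (5.9), the distance from $H_{\kappa\delta}f_k$ to $\Xi(\mathsf c_k)$ tends to $0$.

In case (3), $\boldsymbol\zeta_k$ lies in the chamber $C$. By Lemma 5.5, $\Xi(\mathsf c_k)$ is then a point depending only on $C$.

In case (2), we may take $\boldsymbol\zeta_k=\boldsymbol\zeta$. Then $\mathsf c_k$ converges to a configuration determined by $\kappa$ and the shape, and $\Xi(\mathsf c_k)$ converges by continuity.

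In both cases, $H_{\kappa\delta}f_k$ converges along the whole sequence, to a point that depends only on $\kappa$ and the given point of $\mathcal X_\omega$. Let $\kappa\to0$ in (5.10). ∎

## 6. Proofs of Theorems 1 and 2 and Corollary 3

### 6.1. The completion

*Proof of Theorem 1.* Each point of $\mathcal B_d^\circ\sqcup\bigsqcup\mathcal X_\omega$ arises from some sequence as in (1), (2) or (3). By Propositions 3.3 and 5.6, it determines a point of the completion. These points are distinct, by Proposition 3.3, Corollary 4.2 and Proposition 4.4.

Now take a Cauchy sequence. Either a subsequence satisfies (1), or $|\lambda|\to1$. In the second case $y_\omega\to\infty$ for some $\omega$, by Corollary 4.2. A subsequence then satisfies (2) or (3), according to whether $\operatorname{dist}(\boldsymbol\zeta(f_k),R_\omega)/\epsilon$ is bounded. So we have found all points of the completion. Applying the same argument to every subsequence proves the "only if" statements. ∎

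*Proof of Corollary 3.* By Theorem 1, the slice $\{\lambda=0\}$ has compact closure in the completion. So each polynomial in its Euclidean boundary is the limit of a Cauchy sequence.

Consider the set of $b$ for which the free critical point of $z^{d-1}(z-b)$ is attracted to $0$. Let $\Omega$ be its component containing $b=0$. It is bounded and its polynomials lie in the slice, and $\partial\Omega$ is uncountable.

A geometrically finite parameter in $\partial\Omega$ has a parabolic cycle or a preperiodic free critical point. These are countably many algebraic conditions. Each fails either at $b=0$ or for large $b$, so only countably many parameters satisfy one of them. ∎

### 6.2. The metric on the parabolic strata

For Theorem 2 we need a bound on the diameter of $\mathcal X_\omega$ that is independent of $q$. It comes from the following formula.

**Lemma 6.1.** *Let $f_k=f_{\mathsf c_k,\alpha_k}$, where $\alpha_k\to0$ and $\mathsf c_k$ converges to a configuration over a fixed $\boldsymbol\zeta\in R_\omega$. Let $T$ be the limiting cycle of maps, acting on $\mathbb Z/q\times\mathbb R$. Take tangent vectors $\vec v_k$ with $|w_k|\lesssim\delta/\rho$, where $t\asymp\delta$. Suppose that $w_k/\alpha_k\to w$ in the rescaled coordinate at each site. Then*
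$$\lim\|\vec v_k\|^2=\frac{\int\big(w'+(\eta\circ T)\,T''/T'^2\big)^2\,dX}{\int\log T'\,dX},\qquad\eta=-\sum_{l\ge0}\frac{w\circ T^l}{(T^l)'}.$$

*Proof.* As in Lemma 3.1, the $w_k$ satisfy bounds on complex disks, so their derivatives converge too. Fix $X$ whose $T$-orbit avoids the poles. Each term of the series for $\eta_k/\alpha_k$ converges.

By (5.6) and (5.7), the remainder after $qN$ terms is $O\big((\mathfrak a(x)(G^N)'(x))^{-1/2}\big)$. Moreover $(T^{qN})'(X)\to\infty$. Otherwise (5.6) and $\mathfrak a\asymp\min(1,K')$ would bound the factors of this derivative away from $1$, a contradiction. So $\eta_k/\alpha_k\to\eta$ almost everywhere.

By (5.8), $|\dot\phi_k|\lesssim\epsilon/\rho$. Also $\log F'\le\sum_j\log(1+C\delta/|x-s_j|^2)$. Dominated convergence now applies to the numerator and the denominator of (2.6). ∎

**Lemma 6.2.** *For $d\ge4$, the diameter of $\mathcal X_\omega$ is bounded in terms of $d$ alone.*

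*Proof.* Lemma 6.1 applies to variations of $(\mathbf b,\mathbf r)$, for which $w=\dot T/T'$. It also applies to the heat flow at any time $\kappa\delta$ with $\kappa>0$, by Proposition 3.2 and Lemma 3.4.

At a site without zeros, $T_i$ is the identity and $w=0$. So the limiting speeds do not change if we delete these sites. The shorter cycle occurs for a root of unity of order at most $n$. Hence the limiting speeds satisfy Propositions 5.3 and 5.4 with constants independent of $q$.

Start from any shape, approximated by maps with $\theta=0$. Run the heat flow up to $\kappa=1$. By Proposition 5.3(1) and dominated convergence in $\kappa$, the limiting length is bounded in terms of $d$. We arrive at $\Xi(\mathsf c)$, where $1\le r_j\le d$ and the $b_j$ at each site are $c(d)$-separated.

List all the $b_j$ on one line, and let $g$ be the largest gap between consecutive values. If $g<1$, the configuration lies, up to translation, in a compact family that depends only on $d$. In that case add $s$ times its rank to each $b_j$, for $0\le s\le1$, breaking ties arbitrarily. This has bounded length by Proposition 5.3(2), and it makes $g\ge1$.

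Now translate the points to the right of the gap, so that $g\to\infty$. Apply Proposition 5.4 with $\ell\asymp\alpha g$ and with $V$ constant on each of the two groups. The limiting length element is $O(g^{-5/4})\,dg$, so the total length is bounded. By Theorem 1(3), this path converges to $*_\omega$. ∎

### 6.3. The quasi-isometry

*Proof of Theorem 2.* The set $\{\delta\ge1\}$ is bounded, by Theorem 1. If $\delta\le1$, then $y_\omega\ge\sqrt3/2$ for some $\omega$. By Proposition 5.1 and Lemma 6.2, $f$ is then within bounded distance of $*_\omega$. So the points $*_\omega$ are coarsely dense.

If $\omega$ and $\omega'$ are adjacent in $\mathcal F$, choose $f$ with $y_\omega=y_{\omega'}=1$. The same two results bound $d_{WP}(*_\omega,*_{\omega'})$. So the map $\omega\mapsto*_\omega$ is Lipschitz.

For the lower bound, let $\pi(f)$ be a root of unity that maximizes $y_\omega$ when $\delta\le1$, and put $\pi(f)=1$ otherwise. Two multipliers at hyperbolic distance at most $1$ give vertices at bounded distance in $\mathcal F$. We claim that there is $c>0$ such that $\pi(f)$ and $\pi(g)$ are at bounded distance whenever $d_{WP}(f,g)<c$. There are three cases.

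- If $\delta(f)\ge1/10$, then $\delta(g)\ge1/20$ by Proposition 3.3. Only finitely many values of $\pi$ occur in this range.
- If $y(f)\ge20$, then by Proposition 4.1 a short path from $f$ cannot leave its Ford horoball. So $\pi(g)=\pi(f)$.
- Otherwise, Proposition 4.1 shows that the two multipliers are at hyperbolic distance at most $1$.

Since $d_{WP}$ is a path metric, $\pi$ is coarsely Lipschitz. It equals $\omega$ on the maps close to $*_\omega$. Hence $d_{\mathcal F}(\omega,\omega')\lesssim d_{WP}(*_\omega,*_{\omega'})+1$. ∎
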